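\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Claim}{Claim}
\numberwithin{equation}{section}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\title[Sharp stability on the projective plane and the sphere]{Sharp stability
of the isoperimetric inequalities for all eigenvalues of the Laplacian on the
projective plane and the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
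\begin{document}
\begin{abstract}
The $k$-th non-zero eigenvalue of the Laplacian on a projective plane of unit
area is at most $4\pi(2k+1)$. For every $k\ge2$ we strengthen this inequality
by a remainder of optimal order. The deficit controls the squared $H^{-1}$
distance to a round projective plane with $k-1$ round bubbles, and also the
first power of the relative scales of the bubbles. In particular, all
maximizing sequences are found. The same result holds on the sphere, where it
proves a conjecture of Karpukhin, Nahon, Polterovich and Stern. We also show
that the conjectured extension of the bound $20\pi$ for the second eigenvalue
to $\mathbb{RP}^n$ is false for large $n$.
\end{abstract}
\maketitle

\section{Introduction}

Consider a closed surface $M$ with a Riemannian metric $g$, and denote by
$$
0=\lambda_0(M,g)<\lambda_1(M,g)\le\lambda_2(M,g)\le\dots
$$
the eigenvalues of the operator $\Delta=-\operatorname{div}\nabla$. The
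isoperimetric problem for these eigenvalues asks for the numbers
$$
\Lambda_k(M)=\sup_g\bar\lambda_k(M,g),\qquad
\bar\lambda_k(M,g)=\lambda_k(M,g)\Area(M,g).
$$

Hersch~\cite{Hersch} found in 1970 that $\Lambda_1(\Sp)=8\pi$, and Li and
Yau~\cite{LY} found in 1982 that $\Lambda_1(\RP)=12\pi$. In both cases only
round metrics are maximal.

The value $\Lambda_2(\Sp)=16\pi$ is due to Nadirashvili~\cite{N}, with another
proof by Petrides~\cite{P14}. Nadirashvili and Penskoi~\cite{NP} showed that
$$
\Lambda_2(\RP)=20\pi.
$$
This value is approached when the surface degenerates to a round projective
plane and a round sphere with areas in the ratio $3:2$. They asked whether
there are other maximizing sequences.

Karpukhin, Nadirashvili, Penskoi and Polterovich~\cite{KNPP} on the sphere, and
Karpukhin~\cite{K} on the projective plane, then proved that for all $k\ge1$
\begin{equation}\label{values}
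\Lambda_k(\Sp)=8\pi k,\qquad\Lambda_k(\RP)=8\pi k+4\pi.
\end{equation}

The next problem is to find what is controlled by the \emph{deficit}
$$
D(g)=\Lambda_k(M)-\bar\lambda_k(M,g).
$$
Karpukhin, Nahon, Polterovich and Stern~\cite{KNPS} proved on both surfaces
that for $k=1$ a small deficit controls the squared $H^{-1}$ distance to a
round metric. For $k=2$ on the sphere they bounded the squared $(C^1)^*$
distance to the sum of a round measure and a Dirac measure. Their method rests
on a min-max characterization~\cite{KS} known for $k\le2$, and gives further
results on the second eigenvalue. The estimate for all $k$ on the sphere is
their Conjecture~1.7.

Recently Wang and Zeng~\cite{WZ} bounded the deficit for $k=2$ on the sphere
from below by a sharp exponential function of $\lambda_1$.
Vinokurov~\cite{V} proved that maximizing sequences in a conformal class
subconverge weakly to a maximizer if $\Lambda_k>\Lambda_{k-1}+8\pi$. By
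\eqref{values}, this condition fails on both surfaces for all $k\ge2$.

From now on $M$ is $\RP$ or $\Sp$, $k\ge2$, $g_0$ is the metric of curvature
one and $dv$ is its area measure. Up to a diffeomorphism every metric is
conformal to $g_0$, so we consider only such metrics. Let
$\pr:\Sp\to\RP$ be the projection.

We view the unit ball $\mathbb{B}^3$ as the hyperbolic space with distance $d$.
The hyperbolic translation taking $x$ to $0$ induces a conformal
transformation $T_x$ of $\Sp$. The measure
$$
\gamma_x=|\nabla T_x|^2dv=2\left(\frac{1-|x|^2}{|x-y|^2}\right)^2dv(y)
$$
is the area measure of a round metric with $\lambda_1=1$ and area $8\pi$.

\begin{Definition}
A configuration is a $k$-tuple $x=(x_0,\dots,x_{k-1})$ of points of
$\mathbb{B}^3$, with $x_0=0$ if $M=\RP$. On $\Sp$ put
$\beta_i=\gamma_{x_i}$. On $\RP$ put $\beta_0=6\,dv$ and
$\beta_i=\pr_*\gamma_{x_i}$ for $i\ge1$. Let
$$
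\nu_x=\beta_0+\dots+\beta_{k-1},\qquad
\eps(x)=\max_{i\ne j}e^{-d(x_i,x_j)},
$$
where on $\RP$ the distance $d(x_i,x_j)$ is replaced by
$\min_\pm d(x_i,\pm x_j)$. The model metric $h_x$ is the conformal metric with
area measure $\nu_x$.
\end{Definition}

The area of $h_x$ is $\Lambda_k(M)$. Its $H^1$ and $H^{-1}$ norms are
$$
\|f\|_x^2=\int|\nabla f|^2dv+\int f^2d\nu_x,\qquad
\|\eta\|_{x,*}=\sup\Bigl\{\int f\,d\eta\ :\ f\in C^\infty,\ \|f\|_x\le1\Bigr\}.
$$
Our main result is the following.

\begin{Theorem}\label{main}
Let $M$ be $\RP$ or $\Sp$, let $k\ge2$ and $D_0<4\pi$. There is a constant
$C=C(k,D_0)$ such that every metric $g$ with $D(g)\le D_0$ admits a
configuration $x$ with
\begin{equation}\label{maineq}
\bigl\|\lambda_k(M,g)\,dv_g-\nu_x\bigr\|_{x,*}^2+\eps(x)\le
C\bigl(\Lambda_k(M)-\bar\lambda_k(M,g)\bigr).
\end{equation}
\end{Theorem}

The term $\eps(x)$ has the right order at every configuration.

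\begin{Theorem}\label{model}
There are constants $c,C>0$ depending only on $k$ such that
$c\,\eps(x)\le D(h_x)\le C\eps(x)$ for all configurations $x$.
\end{Theorem}

\begin{Corollary}\label{dirac}
For every metric $g$ there are points $q_1,\dots,q_{k-1}\in M$, not necessarily
distinct, and a conformal transformation $\Psi$, the identity if $M=\RP$, such
that
$$
\Bigl\|\lambda_k(M,g)\Psi_*dv_g-\sigma_M-8\pi\sum_{i=1}^{k-1}\delta_{q_i}
\Bigr\|^2_{(W^{1,4}(M,g_0))^*}\le C(k)\,D(g).
$$
Here $\sigma_{\RP}=6\,dv$ and $\sigma_{\Sp}=2\,dv$.
\end{Corollary}

\begin{Remark}
Theorem~\ref{main} answers the question of~\cite{NP} for all $k$. Every
maximizing sequence on $\RP$ splits into a round projective plane and $k-1$
round spheres, with the ratio of areas $3:2$. By Theorem~\ref{model}, every
arrangement of the spheres occurs.
\end{Remark}

\begin{Remark}
We prove Theorem~\ref{main} and Corollary~\ref{dirac} for all non-atomic
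measures of index at most $k$, see Section~\ref{measures}. Since
$C^1\subset W^{1,4}$, this includes~\cite[Conjecture~1.7]{KNPS}. On $\RP$ the
power $2$, the Sobolev exponent $4$ and the threshold $4\pi$ cannot be
improved, see Section~\ref{proofs}.
\end{Remark}

\begin{Remark}
The proof takes~\eqref{values} as an input. The constants come from a
compactness argument and are not explicit.
\end{Remark}

Another way to extend~\cite{NP} is to raise the dimension. Kim~\cite{Kim}
conjectured that a metric on $\mathbb{RP}^n$, $n\ge3$, which is conformal to the
round one and has the same volume satisfies
\begin{equation}\label{kim}
\lambda_2<\bigl((2n+2)^{n/2}+2n^{n/2}\bigr)^{2/n}.
\end{equation}
For $n=2$ this is the bound $20\pi$. We disprove this conjecture, although the
case of small $n\ge3$ remains open.

\begin{Theorem}\label{high}
Inequality~\eqref{kim} is false for all sufficiently large $n$.
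\end{Theorem}

In Section~\ref{measures} we pass from metrics to measures and find the
maximal measures. In Section~\ref{profiles} we decompose a sequence of measures
into profiles. Section~\ref{gluing} attaches an almost harmonic map to a
configuration, and Section~\ref{local} uses this map to prove~\eqref{maineq}
along a maximizing sequence. Section~\ref{models} deals with the model metrics,
and Section~\ref{dimension} with Theorem~\ref{high}. Theorems~\ref{main}
and~\ref{model} and Corollary~\ref{dirac} are proved in Section~\ref{proofs}.

The scheme of compactness followed by a local estimate goes back to Bianchi and
Egnell~\cite{BE}. The idea of testing a sphere-valued map $U$ against
$\varphi U$, used in Claim~\ref{c3}, is taken from~\cite{KNPS}.

\section{Measures of finite index and harmonic maps}\label{measures}

In this Section we show that passing from metrics to measures, as
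in~\cite{Kok}, does not create new maximizers.

For a finite Borel measure $\mu\ge0$ on $M$ and smooth functions $f,f'$ put
$$
Q_\mu(f,f')=\int\nabla f\cdot\nabla f'\,dv-\int ff'\,d\mu,\qquad
Q_\mu(f)=Q_\mu(f,f).
$$
For vector-valued functions we sum over the components. A subspace is called
negative if $Q_\mu$ is negative definite on it. The \emph{index} $\ind\mu$ is
the supremum of the dimensions of negative subspaces. It is conformally
invariant, and $\ind\mu\ge1$ if $\mu\ne0$.

If $\ind\mu\le k$, we put $D(\mu)=\Lambda_k(M)-\mu(M)$. The measure
$\mu=\lambda_k(M,g)\,dv_g$ has index at most $k$, and $D(\mu)=D(g)$.

We use two elementary facts. First, points have zero capacity. Hence, if $\mu$
has no atoms, a negative subspace stays negative after multiplication by a
suitable logarithmic cut-off vanishing near a given finite set. Second, suppose
that $\ind\mu\le k$ and that $y_1,\dots,y_k$ are $Q_\mu$-orthogonal, with
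$G_a=-Q_\mu(y_a)>0$. Then
\begin{equation}\label{P}
P(f):=Q_\mu(f)+\sum_a\frac{Q_\mu(f,y_a)^2}{G_a}\ge0\quad\text{for all }f.
\end{equation}
Indeed, $P(f)$ is the value of $Q_\mu$ at $f+\sum_aQ_\mu(f,y_a)y_a/G_a$, and this
function is $Q_\mu$-orthogonal to all $y_a$.

Let us recall the index bounds behind~\eqref{values}.

\begin{Theorem}[Ejiri~\cite{E86,E98}, Karpukhin~\cite{K}]\label{index}
Let $u:M\to\mathbb{S}^N$ be a non-constant smooth harmonic map and
$j=\ind(|\nabla u|^2dv)$.
\begin{itemize}
\item[(i)] If $M=\Sp$, then $\int|\nabla u|^2dv=8\pi m$ with $m\in\mathbb{N}$.
If $m>1$ then $j\ge m+1$. If $m=1$ then $|\nabla u|^2dv=\gamma_x$ for some $x$.
\item[(ii)] If $M=\RP$, then $\int|\nabla u|^2dv=4\pi m$ with $m\in\mathbb{N}$,
and $j\ge(m-1)/2$. Equality holds only for $m=3$, and then $u$ is the Veronese
map, so $|\nabla u|^2=6$.
\end{itemize}
\end{Theorem}

The next statement follows from Theorem~\ref{index} and a general regularity
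theorem in the recent preprint~\cite{V}, see also~\cite{AS,KS}. We include a
short proof. The use of trace class operators and maps to the Hilbert sphere is
close to~\cite{V}.

\begin{Proposition}\label{rigid}
Let $\sigma\ne0$ be a non-atomic measure of finite index $j$. Then
$\sigma(M)\le\Lambda_j(M)$. If equality holds, then $j=1$, and
$\sigma=\gamma_x$ on $\Sp$, $\sigma=6\,dv$ on $\RP$.
\end{Proposition}

\noindent{\bf Proof.} Every point has a neighborhood such that $Q_\sigma\ge0$
on functions supported in it. Otherwise, cutting off near this point, we would
find infinitely many negative functions with disjoint supports. A partition of
unity gives $\int f^2d\sigma\le C\|f\|^2_{H^1}$. Thus $\sigma$ vanishes on sets
of zero capacity, and $Q_\sigma$ extends to $H^1$, whose elements we take
quasi-continuous.

Let $Y$ be a negative subspace of dimension $j$ and let $Z\subset H^1$ be its
$Q_\sigma$-orthogonal complement. Then $Q_\sigma\ge0$ on $Z$. In particular $Z$
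contains no non-zero constant, so it is a Hilbert space for the Dirichlet
product.

Consider the weak-$*$ compact convex set of operators $T\ge0$ on $Z$ with
$\tr T\le\Lambda_j$. Write $T=\sum_aU^a\otimes U^a$ and
$U=(U^a)\in H^1(M,\ell^2)$, so that $\tr T=\int|\nabla U|^2dv$. For smooth
$\rho>0$ with $\int\rho\,dv=1$ put
$$
F(T,\rho)=\int(|U|^2-1)\rho\,dv.
$$
This function is affine in each variable. It is weak-$*$ continuous in $T$ by
Rellich's theorem. For a given $\rho$, the span of the first $j+1$
eigenfunctions of $\rho g_0$ contains a non-zero $f\in Z$, and
$\int|\nabla f|^2dv\le\Lambda_j\int f^2\rho\,dv$. Hence $F(T,\rho)\ge0$ for a
multiple $T$ of $f\otimes f$. By the minimax theorem~\cite{Sion}, a single $T$
satisfies $F(T,\rho)\ge0$ for all $\rho$. Then $|U|\ge1$ almost everywhere,
hence quasi-everywhere, and
$$
\sigma(M)\le\int|U|^2d\sigma\le\int|\nabla U|^2dv\le\Lambda_j.
$$

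Suppose that equality holds. Then $|U|=1$ $\sigma$-almost everywhere and
$Q_\sigma(U^a)=0$. So $U^a$ is $Q_\sigma$-orthogonal to both $Z$ and $Y$, that
is, $\Delta U=U\sigma$. Write $U=s\omega$ with $s=|U|$. Testing with
$(s-1)\omega$ gives $\int(|\nabla s|^2+s(s-1)|\nabla\omega|^2)\,dv=0$, so
$|U|\equiv1$. Testing with $\varphi U$ gives $\sigma=|\nabla U|^2dv$.

Let us check that $U$ is continuous, following H\'elein~\cite{Helein}. The
fields $A^{ab}=U^a\nabla U^b-U^b\nabla U^a$ are divergence free, and
$$
\Delta U^a=\sum_bA^{ab}\cdot\nabla U^b,\qquad\sum_{a,b}\|A^{ab}\|^2_2<\infty.
$$
On a disc, Wente's inequality~\cite[Section~3.1]{Helein} gives continuous
solutions of $\Delta v^{ab}=A^{ab}\cdot\nabla U^b$ with
$\|v^{ab}\|_\infty\le C\|A^{ab}\|_2\|\nabla U^b\|_2$. The functions
$v^a=\sum_bv^{ab}$ satisfy $\sum_a\|v^a\|^2_\infty<\infty$, and $U^a-v^a$ is
harmonic. Hence $U$ is a continuous map to $\ell^2$.

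Near a point $p$ the function $h=U(p)\cdot U-0.8$ takes values in $[0.1,0.2]$,
and $\Delta h\ge0.9\,\sigma$. Testing with $\varphi^2/h$ gives
$4\int\varphi^2d\sigma\le\int|\nabla\varphi|^2dv$ for $\varphi$ supported near
$p$. Therefore
$$
\int f^2d\sigma\le\frac14\int|\nabla f|^2dv+C\int f^2dv
$$
for all $f$. By Rellich's theorem the kernel of $Q_\sigma$ has finite
dimension. So $U$ is a continuous weakly harmonic map to a finite-dimensional
sphere, and is smooth~\cite{Helein}. Theorem~\ref{index} finishes the proof.
$\Box$

\section{Bubbles and profiles}\label{profiles}

In this Section we describe sequences of measures of bounded index. Similar
decompositions appear in~\cite{P18,KNPP2,V25}.

A point $x_i\in\mathbb{B}^3$ close to the boundary has a \emph{center}
$p_i\in M$, the image of $x_i/|x_i|$, and a \emph{scale} $r_i=e^{-d(0,x_i)}$.
Let $z_i$ be a stereographic coordinate centered at $p_i$ such that $|z_i|<1$ is
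the disc of radius $\pi/2$. The rescaled coordinate
$z_i/r_i\in\mathbb{C}\cup\{\infty\}=\Sp$ takes $\gamma_{x_i}$ to
$\gamma_0=2\,dv$. For the point $x_0$, which will be $0$ or close to $0$, put
$r_0=1$ and choose any $p_0$. Let $\beta_i=b_i\,dv$ and
$$
\varrho_i=r_i+\dist(\cdot,p_i),\qquad L_{ij}=r_i+r_j+\dist(p_i,p_j),\qquad
\eps_{ij}=\frac{r_ir_j}{L_{ij}^2}.
$$
The formula for $\gamma_x$ and the hyperbolic law of cosines give
$$
b_i\asymp r_i^2\varrho_i^{-4},\qquad e^{-d(x_i,x_j)}\asymp\eps_{ij},
$$
with the above convention on signs for $\RP$.

\begin{Definition}
Let $\mu_n$ be a bounded sequence of measures on $M$. Its limit in the base
frame is its weak limit on $\Sigma_0=M$. A bubble frame is a sequence $x_i^n$
with $|x_i^n|\to1$. The limit in this frame is the weak limit on
$\Sigma_i=\Sp$ of the image of $\mu_n|_{\{|z_i|<1\}}$ under $z_i/r_i$. The
non-atomic part $\sigma_i$ of a limit is called a profile. Two frames are
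separated if $\eps_{ij}\to0$.
\end{Definition}

We pass to subsequences freely. If $\eps_{ij}$ stays away from $0$, the profiles
in the two frames differ by a conformal map.

Consider the base frame and finitely many pairwise separated bubble frames. Let
$F_i\subset\Sigma_i$ be the finite set of limits, in the $i$-th frame, of the
centers of the other bubbles, together with $\infty$ if $i\ge1$. A compact set
$K\subset\Sigma_i\setminus F_i$ corresponds to a set $K^n\subset M$. For large
$n$,
\begin{equation}\label{thick}
\varrho_i\le C_Kr_i,\qquad\varrho_l\ge c_KL_{il}\quad(l\ne i)
\qquad\text{on }K^n.
\end{equation}
The second inequality is clear if $L_{il}/r_i\to\infty$. Otherwise
$r_l/r_i\to0$, and it follows from the definition of $F_i$. By~\eqref{thick},
such sets taken in different frames are disjoint for large $n$. We transplant
functions from $K$ to $K^n$ without changing notation.

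If $\ind\mu_n\le k$, a limit has at most $k$ atoms other than $\infty$, because
each of them carries a negative function with small support. We add these atoms
to $F_i$.

\begin{Proposition}\label{decomp}
Let $\mu_n$ be non-atomic measures with $\ind\mu_n\le k$. Along a subsequence
there are pairwise separated frames $0,\dots,m$, where $0$ is the base frame,
such that $\sigma_i\ne0$ for $i\ge1$ and
$$
\sum_i\ind\sigma_i\le k,\qquad\sum_i\sigma_i(\Sigma_i)=\lim\mu_n(M).
$$
\end{Proposition}

\noindent{\bf Proof.} Negative subspaces for the $\sigma_i$ can be chosen with
supports away from $F_i$. Transplanting them gives the inequality for any
family of separated frames. So we can choose a subsequence and a family for
which $m$ is maximal.

Exhaust $\Sigma_i\setminus F_i$ by compact sets so slowly that the corresponding
subsets of $M$ are disjoint and the restrictions of $\mu_n$ to them converge to
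$\sigma_i$. Let $\omega_n$ be the restriction of $\mu_n$ to the rest of $M$. By
maximality, all profiles of $\omega_n$ vanish, in any frame and along any
subsequence. We must show that $\omega_n(M)\to0$.

Suppose that $\omega_n(M)\to a>0$. We claim that in some frame the limit of
$\omega_n$ has an atom $q\ne\infty$ of mass less than $a$. This is true in the
base frame unless $\omega_n$ concentrates at one point. In that case restrict
$\omega_n$ to a small disc around this point and view the disc in $\Sp$. By
Hersch's lemma~\cite{Hersch}, some $T_{x^n}$ moves the center of mass to the
origin. The sequence $x^n$ tends to the point of concentration, so it is a
bubble frame. The limit in this frame is purely atomic and has center of mass
$0$. Hence it has at least two atoms, and the claim follows.

Logarithmic cut-offs on slowly shrinking annuli around $q$ now give two
functions on $M$ with values in $[0,1]$ and disjoint supports. Their Dirichlet
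integrals tend to $0$, and each equals $1$ on a set whose $\omega_n$-mass is
bounded below. Restrict $\omega_n$ to one of these sets, repeat the
construction and multiply the cut-offs. After $k$ steps we have $k+1$ functions
with disjoint supports on which $Q_{\mu_n}<0$. This is a contradiction. $\Box$

Call a profile \emph{standard} if it is $\sigma_M$ in the base frame, or
$\gamma_0$ in a bubble frame.

\begin{Corollary}\label{satur}
Suppose also that $D(\mu_n)\le D_0<4\pi$. After conformal transformations of
$\mu_n$ if $M=\Sp$, we may assume that $\sigma_0\ne0$ and
$\sum\ind\sigma_i=k$. If $D(\mu_n)\to0$, we may assume that $m=k-1$ and that all
profiles are standard.
\end{Corollary}

\noindent{\bf Proof.} On $\Sp$ we move a non-zero profile to the base frame and
decompose again. By Proposition~\ref{rigid}, the total mass of the profiles is
at most $8\pi\sum\ind\sigma_i$, plus $4\pi$ if $M=\RP$ and $\sigma_0\ne0$. This
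gives the first statement. If $D(\mu_n)\to0$, each profile realizes equality in
Proposition~\ref{rigid}. It remains to move each frame by a bounded distance.
$\Box$

\begin{Lemma}\label{bound}
Suppose that $\ind\mu_n\le k$ and $\sum\ind\sigma_i=k$ for some pairwise
separated frames. Then for large $n$ and all $f$
$$
\int f^2d\mu_n\le C\Bigl(\int|\nabla f|^2dv+\sum_i\int f^2d\beta_i\Bigr).
$$
\end{Lemma}

\noindent{\bf Proof.} Denote the bracket by $\|f\|^2$. Choose maximal negative
subspaces $Y_i$ for $\sigma_i$, supported in compact sets
$K_i\subset\Sigma_i\setminus F_i$. Given $q\in K_i$, there is another choice of
$Y_i$ which vanishes near $q$. Since $\ind\mu_n\le k$, it follows that for large
$n$ we have $Q_{\mu_n}\ge0$ on functions supported in a fixed small disc around
$q$. A partition of unity gives $\int_{K_i^n}f^2d\mu_n\le C\|f\|^2$. Therefore
$|Q_{\mu_n}(f,y)|\le C\|f\|$ for $y$ in a bounded subset of $Y=\bigoplus Y_i$.
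Since $Q_{\mu_n}|_Y$ converges to a negative definite form, the Lemma follows
from~\eqref{P}. $\Box$

\section{An almost harmonic map associated with a configuration}\label{gluing}

Consider a sequence of configurations with $x_0\to0$ and $\eps(x)\to0$. We omit
the index $n$, order the bubbles so that $r_1\ge\dots\ge r_{k-1}$, and write
$\eps=\max\eps_{ij}\asymp\eps(x)$. Then $r_i\le C\eps$ for $i\ge1$. Integrals
with no indicated measure are taken with respect to $dv$.

Let $u_0$ be $T_{x_0}$ on $\Sp$, and the Veronese map to $\mathbb{S}^4$ on $\RP$.
Then $|\nabla u_0|^2=b_0$ and $\Delta u_0=b_0u_0$.

Fix a smooth function $\theta$ equal to $1$ on $[0,\frac12]$ and to $0$ on
$[\frac34,\infty)$. For $i\ge1$ define
$u_i=(s_i,t_i):M\to\Sp\subset\mathbb{R}\times\mathbb{R}^2$ by
$$
s_i=\frac{1-|\zeta|^2}{1+|\zeta|^2},\qquad t_i=\frac{2\zeta}{1+|\zeta|^2},
\qquad\zeta=r_i\theta(|z_i|)\frac{z_i}{|z_i|^2},
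$$
extended by $(1,0)$. On $|z_i|\le\frac12$ this is $T_{x_i}$, up to an orthogonal
transformation. Hence
\begin{gather}
|t_i|\le Cr_i\varrho_i^{-1},\qquad|\nabla u_i|\le Cr_i\varrho_i^{-2},\qquad
|\nabla^2u_i|\le Cr_i\varrho_i^{-3},\label{decay}\\
|\nabla u_i|^2=b_i+O(r_i^2),\qquad\Delta u_i=b_iu_i+O(r_i).\label{almost}
\end{gather}
We glue these maps by the rule
$$
U_0=u_0,\qquad U_i=(s_iU_{i-1},t_i),\qquad U=U_{k-1}.
$$
All these maps take values in unit spheres. Put $w_i=\prod_{l>i}s_l$. The first
coordinates of $U$ form the vector $w_iU_i$, and the remaining ones form a
vector of squared length $1-w_i^2$.

\begin{Lemma}\label{glue}
\begin{itemize}
\item[(i)] $|\nabla U|^2=\sum_iw_i^2b_i+O(\eps^2)$, and
$|\nabla U_l|^2\asymp b_0+\dots+b_l$ for every $l$.
\item[(ii)] $\int(1-w_i^2)b_i\le C\eps$, and $\int\sqrt{b_ib_l}\to0$ for $i\ne l$.
\item[(iii)] Let $K\subset\Sigma_i\setminus F_i$ be the complement of small
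discs. On $K^n$ we have $r_i^2b_l\le C_K\eps^2$ for $l\ne i$, and
$$
U=A_iu_i+c_i+E_i,\qquad|E_i|+r_i|\nabla E_i|\le C_K\eps,\qquad
1-w_i^2=|c_i|^2+o(\eps).
$$
Here $A_i$ is a linear map of norm at most $1$, and $c_i$ is a constant vector
whose coordinates in the block $w_iU_i$ vanish. For $i=0$ one can take $A_0$ to
be the inclusion and $c_0=0$.
\end{itemize}
\end{Lemma}

\noindent{\bf Proof.} (i) We have
$|\nabla U_l|^2=|\nabla u_l|^2+s_l^2|\nabla U_{l-1}|^2$. This gives the formula
and the upper bound. The lower bound follows by induction where
$s_l^2\ge\frac12$. Elsewhere $\varrho_l\le Cr_l$, so
$|\nabla u_l|^2\ge cr_l^{-2}\ge c\,b_m$ for all $m\le l$.

(ii) Note that $1-w_i^2\le\sum_{l>i}|t_l|^2$, that
$\varrho_i+\varrho_l\ge L:=L_{il}$, and that $L/r_i$ and $L/r_l$ are at most
$1/\eps_{il}$. Let $l>i$. The region $\varrho_l\ge L/2$ contributes at most
$Cr_l^2/L^2\le C\eps_{il}$ to $\int|t_l|^2b_i$. The rest contributes at most
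$C\eps_{il}^2\log(1/\eps_{il})$. In the same way,
$\int r_ir_l\varrho_i^{-2}\varrho_l^{-2}\le C\eps_{il}\log(1/\eps_{il})$.

(iii) By~\eqref{thick} and~\eqref{decay}, on $K^n$ we have
$r_i|\nabla u_l|\le C_K\eps$ and $r_i^2b_l\le C_K\eps^2$ for $l\ne i$. We also
have $|t_l|\le C_K\sqrt\eps$ for $l>i$, and $|t_l|\le C_K\eps$ if $i=0$. It
remains to replace each $u_l$, $l\ne i$, in the formula for $U$ by its value at
one point of $K^n$. $\Box$

\section{The stability estimate along a maximizing sequence}\label{local}

\begin{Proposition}\label{localprop}
Let $\mu_n$ be non-atomic measures with $\ind\mu_n\le k$. Suppose that the base
frame and $k-1$ pairwise separated bubble frames have standard profiles. Then
along a subsequence there are configurations $x^n$, at hyperbolic distance
$o(1)$ from these frames, such that
$$
\|\mu_n-\nu_{x^n}\|^2_{x^n,*}+\eps(x^n)\le CD(\mu_n),
$$
where $C$ does not depend on $n$.
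\end{Proposition}

\noindent{\bf Proof.} Fix a small $\tau>0$. Choose smooth functions
$0\le\chi_i\le1$, supported in sets $K_i$ as in Lemma~\ref{glue}(iii), with
$$
\int|\nabla\chi_i|^2+\int(1-\chi_i^2)\,d\sigma_i\le\tau.
$$
Below, the constants $c$, $C$ and $O(\cdot)$ depend neither on $n$ nor on
$\tau$, unless they carry the index $\tau$. The symbol $o(\cdot)$ refers to
$n\to\infty$ with $\tau$ fixed.

Let us first choose the configuration. We require
\begin{equation}\label{balance}
\int\chi_iT_{x_i}\,d(\mu_n-\nu_x)=0\quad
\text{for }i\ge1,\text{ and for }i=0\text{ if }M=\Sp.
\end{equation}
On $\RP$ the map $T_{x_i}$ is evaluated on the sheet close to $x_i/|x_i|$. Let
$y_i\in\mathbb{B}^3$ be the position of $x_i$ seen in the $i$-th frame. For
small $y_i$, the left-hand sides of~\eqref{balance}, written in these frames,
converge uniformly to
$$
\int\chi_iT_{y_i}\,d(\gamma_0-\gamma_{y_i})=
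-8\int_{\Sp}\chi_i(\omega)(\omega\cdot y_i)\,\omega\,dv(\omega)+O(|y_i|^2).
$$
The linear part is invertible. By degree theory, \eqref{balance} has solutions
with $y_i\to0$. Such a shift preserves~\eqref{thick} and Lemma~\ref{bound}.

We now omit $n$ and $x$, use the notation of Section~\ref{gluing}, and put
$$
\eta=\mu-\nu,\qquad\Theta^2=\|\eta\|_*^2+\eps,\qquad D=D(\mu),\qquad
q_i(f)=Q_\mu(f,\chi_i).
$$
Let $M_i$ be the mass of $\sigma_i$, which is $8\pi$ or $12\pi$, and let
$m_i=\int\chi_i\,d\sigma_i\le M_i$. The $\chi_i$ have disjoint supports and
$G_i=-Q_\mu(\chi_i)\ge M_i-\tau+o(1)$. So the form
$$
P(f)=Q_\mu(f)+\sum_i\frac{q_i(f)^2}{G_i}
$$
is non-negative by~\eqref{P}. By Lemma~\ref{bound}, $\Theta$ is finite and
\begin{equation}\label{Pbound}
|q_i(f)|\le C\|f\|,\qquad P(f)\le C\|f\|^2.
\end{equation}
Parts (ii) and (iii) of Lemma~\ref{glue} give $|c_i|^2\le C\eps$. Finally, put
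$\xi=\int\chi_0u_0\,d\eta$. Then $|\xi|\le C\Theta$, and $\xi=0$ on $\Sp$.

\begin{Claim}\label{c1}
$q_i(U)=-m_ic_i+o(\Theta)$ for $i\ge1$, and $q_0(U)=-\xi+o(\Theta)$.
\end{Claim}

Indeed, $q_i(U)=Q_\nu(U,\chi_i)-\int U\chi_i\,d\eta$. Substitute
$U=A_iu_i+c_i+E_i$. By~\eqref{almost} and Lemma~\ref{glue}(iii), the first term
is $-m_ic_i+o(\sqrt\eps)$. In the second term the contribution of $A_iu_i$ is
zero by~\eqref{balance} if $i\ge1$, and is $\xi$ if $i=0$. The rest is at most
$C_\tau\sqrt\eps\,\|\eta\|_*=o(\Theta)$.

\begin{Claim}\label{c2}
If $\tau$ is small, then $P(U)+|\xi|^2\le R$, where $R$ denotes a non-negative
quantity of the form $C(D+\tau\eps)+o(\Theta^2)$.
\end{Claim}

Since $|U|=1$ and $\nu(M)=\Lambda_k$, Lemma~\ref{glue} gives
$$
Q_\mu(U)=D-\sum_i\int(1-w_i^2)b_i+O(\eps^2)\le
D-\sum_{i\ge1}(M_i-\tau)|c_i|^2+o(\eps).
$$
By Claim~\ref{c1}, for $i\ge1$ we have
$|q_i(U)|^2/G_i\le M_i^2|c_i|^2/(M_i-\tau)+o(\Theta^2)$. The terms $|c_i|^2$ can
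be of order $\eps$, but they cancel up to a factor $O(\tau)$:
\begin{equation}\label{cancel}
Q_\mu(U)+\sum_{i\ge1}\frac{|q_i(U)|^2}{G_i}\le D+C\tau\eps+o(\Theta^2).
\end{equation}
It remains to bound $\xi$ for $M=\RP$. For $a\in\mathbb{R}^5$ let
$V_a=(a\cdot u_0)u_0-a$. Since $\int(a\cdot u_0)^2=\frac{2\pi}5|a|^2$, we compute
$$
Q_{\beta_0}(V_a)=18\int(a\cdot u_0)^2-12\pi|a|^2=-\frac{24\pi}5|a|^2,\qquad
Q_{\beta_0}(V_a,1)=\frac{48\pi}5a.
$$
Take $a=5\xi/(48\pi)$ and $V=\chi_0V_a$. Since $\mu\to\beta_0$ weakly near
$K_0$,
$$
Q_\mu(V)\le-\Bigl(\frac{24\pi}5-C\sqrt\tau\Bigr)|a|^2+o(\Theta^2),\qquad
q_0(U+V)=O(\sqrt\tau|a|)+o(\Theta).
$$
We have $u_0\cdot V=0$, $Q_{\beta_0}(u_0,V)=0$ and $U=u_0+O_\tau(\eps)$ in
$C^1(K_0)$. Hence $Q_\mu(U,V)=o(\Theta^2)$. Also $q_i(V)=0$ for $i\ge1$. So
$P(U+V)\ge0$ and~\eqref{cancel} give
$|a|^2\le C(D+\tau\eps)+o(\Theta^2)$, which proves Claim~\ref{c2}.

Enlarging $R$, we get from Claims~\ref{c1} and~\ref{c2} that
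$|q_i(U)|^2\le C(R+\eps)$.

\begin{Claim}\label{c3}
$\|\eta\|_*^2\le C(R+\eps)$.
\end{Claim}

Let $\varphi$ be smooth. Since $|U|=1$,
$$
Q_\mu(U,\varphi U)=\int\varphi|\nabla U|^2-\int\varphi\,d\mu.
$$
Lemma~\ref{glue}(i) gives $\|\varphi U\|\le C\|\varphi\|$. By the
Cauchy--Schwarz inequality for $P$ and by~\eqref{Pbound}, the left-hand side is
at most $C\sqrt{R+\eps}\,\|\varphi\|$ in absolute value. By
Lemma~\ref{glue}(i),(ii),
$$
\Bigl|\int\varphi|\nabla U|^2-\int\varphi\,d\nu\Bigr|\le
\sum_i\int|\varphi|(1-w_i^2)b_i+C\eps^2\|\varphi\|\le C\sqrt\eps\,\|\varphi\|.
$$
This proves Claim~\ref{c3}.

\begin{Claim}\label{c4}
$\eps\le CR$.
\end{Claim}

The idea is that the components of $U$ are almost null for $P$, while two of
them, coming from the closest pair of frames, have a $P$-product of order
$\eps$.

Choose $i<j$ with $\eps_{ij}=\eps$. Write $r,z,\varrho,s,w$ for
$r_j,z_j,\varrho_j,s_j,w_j$. Put $\rho=r/\sqrt\eps$, so that $r\ll\rho\to0$. Let
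$B=\{|z|\le\kappa\rho\}$, where $\kappa$ is a small constant which will not
depend on $\tau$.

For $l<j$ we have $L_{lj}^2\ge r_lr/\eps\ge\rho^2$. Hence
$\varrho_l\ge cL_{lj}$ on $B$, and~\eqref{decay} gives
\begin{equation}\label{slow}
|\nabla U_{j-1}|\le\frac{C\eps}r,\qquad|\nabla^2U_{j-1}|\le\frac{C\eps}{r\rho},
\qquad b_l\le\frac{C\eps^2}{r^2}\qquad\text{on }B.
\end{equation}
On the other hand, Lemma~\ref{glue}(i) gives
$|\nabla U_{j-1}(p_j)|^2\ge c\,b_i(p_j)\ge c\,\eps^2/r^2$. Rotate the coordinate
$z=(z^1,z^2)$ so that $|\partial_1U_{j-1}(p_j)|\ge c\eps/r$. Let $e$ be the unit
vector in the direction of $\partial_1U_{j-1}(p_j)$, and let $v=e\cdot U_{j-1}$.
Since $|U_{j-1}|=1$,
$$
v(p_j)=0,\qquad\partial_1v(p_j)\ge c\eps/r,\qquad|v|\le C\eps|z|/r\ \text{ on }B.
$$

Let $t$ be the first component of $t_j$, so that $t=2rz^1/(r^2+|z|^2)$ on $B$.
Let $0\le\psi\le1$ be supported in $B$, equal to $1$ for $|z|\le\kappa\rho/2$,
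with $|\nabla\psi|\le C/(\kappa\rho)$. Put
$$
F=vs,\qquad H=\psi t,\qquad f=Fw,\qquad\phi=Hw.
$$
The functions $f$ and $tw$ are components of $U$ along unit vectors, so
$P(f)\le R$ and $P(tw)\le R$. By~\eqref{decay},
$\|\phi-tw\|\le C\sqrt\eps/\kappa$. Hence
\begin{equation}\label{upper}
|P(f,\phi)|\le C\sqrt R\bigl(\sqrt R+\sqrt\eps/\kappa\bigr).
\end{equation}

Next we show that
\begin{equation}\label{reduce}
P(f,\phi)=Q_\nu(f,\phi)+o(\Theta^2).
\end{equation}
If $m<j$, then $B$ misses $K_m^n$, so $q_m(\phi)=0$. Indeed, at a common point
\eqref{thick} and $\varrho_m\ge cL_{mj}$ would give $L_{mj}\le C_\tau r_m$ and
$L_{mj}\le C_\tau\rho$. This would imply $\eps_{mj}\ge c_\tau\sqrt\eps$, which is
false for large $n$. If $m\ge j$, then $c_m$ has no component along $e$. So
$q_m(f)=o(\Theta)$ by Claim~\ref{c1}, while $|q_m(\phi)|\le C\Theta/\kappa$.
Finally, on $B$ we have
\begin{equation}\label{FH}
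|FH|\le C\eps,\quad|\nabla(FH)|\le\frac{C\eps}\varrho,\quad
|\nabla F|\le\frac{C\eps}r,\quad|\nabla H|\le\frac{Cr}{\varrho^2}.
\end{equation}
Therefore $\|f\phi\|\le C\eps\sqrt{\log(1/\eps)}$ and
$\int f\phi\,d\eta=o(\Theta^2)$. This proves~\eqref{reduce}.

It remains to compute $Q_\nu(f,\phi)$. Integration by parts gives
\begin{align*}
Q_\nu(f,\phi)={}&\int w^2(\nabla F\cdot\nabla H-b_jFH)\\
&+\int FHw\Bigl(\Delta w-w\sum_{l>j}b_l\Bigr)-\int FHw^2\sum_{l<j}b_l.
\end{align*}
The last integral is $O(\eps^2)$ by~\eqref{slow} and~\eqref{FH}. The second is
$o(\eps)$, because~\eqref{almost} and Lemma~\ref{glue}(ii) imply that
$\Delta w-w\sum_{l>j}b_l\to0$ in $L^1$. Replacing $w^2$ by $1$ in the first
integral changes it by at most
$$
C\eps\int(1-w^2)(\varrho^{-2}+b_j)\le
C\eps\sum_{l>j}\int\sqrt{b_jb_l}+C\eps^2=o(\eps),
$$
where we used $r_l\le r$. Thus, by~\eqref{almost},
$$
Q_\nu(f,\phi)=\int H(s\Delta v-2\nabla v\cdot\nabla s)+o(\eps).
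$$
This integral is conformally invariant, and we evaluate it in the flat
coordinate $z$. By~\eqref{slow}, the term with $\Delta v$ is at most
$C\frac\eps{r\rho}\int_B|t|\le C\kappa\eps$. Further,
$\nabla s=4r^2z/(r^2+|z|^2)^2$, so $\int_{\mathbb{R}^2}t\nabla s=(2\pi r,0)$.
Replacing $\nabla v$ by $\nabla v(p_j)$ and $\psi$ by $1$ produces errors
$O(\eps^{3/2})$ and $O(\eps^2/\kappa^2)$. We obtain
$$
Q_\nu(f,\phi)=-4\pi r\,\partial_1v(p_j)+O(\kappa\eps)+o(\eps).
$$
Fix $\kappa$ so small that $|Q_\nu(f,\phi)|\ge c\eps$ for large $n$. Together
with~\eqref{upper} and~\eqref{reduce}, this proves Claim~\ref{c4}.

Claims~\ref{c3} and~\ref{c4} give $\Theta^2\le C(D+\tau\eps)+o(\Theta^2)$, with
$C$ independent of $\tau$. Choosing $\tau$ small and then $n$ large, we get
$\Theta^2\le CD$. $\Box$

\section{Eigenvalues of the model metrics}\label{models}

Colbois and El Soufi~\cite{CE} showed that attaching spheres gives the lower
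bounds in~\eqref{values}. In this Section we estimate the rate of convergence.

\begin{Proposition}\label{modelprop}
One has $\lambda_k(M,h_x)\ge1-C\eps(x)$ for all configurations $x$.
\end{Proposition}

\noindent{\bf Proof.} We may assume that $\eps=\eps(x)$ is small. We work in
$H^1(\Sp)/\mathbb{R}$ with the Dirichlet product. Let $A_y$ be the compact
operator with quadratic form $\min_a\int(f-a)^2d\gamma_y$. Let $A_*$ be the one
with form $\min_a6\int(f_{\rm even}-a)^2dv$.

If $M=\Sp$, let $A^\alpha$ run over the operators $A_{x_i}$. If $M=\RP$, let it
run over $A_*$ and $A_{\pm x_i}$, $i\ge1$, and lift functions to $\Sp$. On the
subspace defined by the $k$ conditions $\int f\,d\beta_i=0$, the Rayleigh
quotient of $h_x$ is at least $\|\sum A^\alpha\|^{-1}$. So it suffices to show
that $\|\sum A^\alpha\|\le1+C\eps$.

We have $A^\alpha=\Pi^\alpha+N^\alpha$, where $\Pi^\alpha$ is the projection on
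the first eigenspace $E^\alpha$, $N^\alpha\Pi^\alpha=0$ and
$0\le N^\alpha\le\frac13$. Take two different operators $A^\alpha$ and
$A^{\alpha'}$. By conformal invariance we may assume that the first is $A_0$ or
$A_*$, and that the second is $A_y$ with center $p$ and scale $r\le\eps$. Let
$u\in E^\alpha$ and $u'\in E^{\alpha'}$ be unit vectors. Then $u$ is bounded in
$C^1$, $u'={\rm const}+O(r/\varrho)$ and $\Delta u'=u'\gamma_y$, where $u'$ is
normalized to have zero $\gamma_y$-mean. Hence
\begin{gather*}
|\langle u,u'\rangle|=\Bigl|\int(u-u(p))u'\,d\gamma_y\Bigr|\le Cr,\\
\langle A^{\alpha'}u,u\rangle+\langle A^\alpha u',u'\rangle\le Cr^2\log(1/r)\le C\eps.
\end{gather*}
Moreover, $\|(A^\alpha)^{1/2}(A^{\alpha'})^{1/2}\|\to0$ as $r\to0$, and the same
holds for the $N$'s. Indeed, the operators are compact, and the unitary
operators $f\mapsto f\circ T_y$ converge weakly to zero.

Let $S$ be the summation map defined on $\bigoplus E^\alpha$, and let
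$N=\sum N^\alpha$. For small $\eps$ we have shown that
$$
\|S^*S\|\le1+C\eps,\qquad\|N^{1/2}S\|\le C\sqrt\eps,\qquad\|N\|\le\tfrac12.
$$
The norm of $\sum A^\alpha=SS^*+N$ equals that of the block matrix
$$
\begin{pmatrix}S^*S&S^*N^{1/2}\\N^{1/2}S&N\end{pmatrix},
$$
and is therefore at most $1+C\eps$. $\Box$

\section{Projective spaces of large dimension}\label{dimension}

In this Section we prove Theorem~\ref{high}. Let $\lambda=2n+2$ be the first
eigenvalue of the round metric $g_0$ on $\mathbb{RP}^n$. The right-hand side
of~\eqref{kim} is at most $\lambda(1+2^{1-n/2})$. So it suffices to find a
conformal metric of the same volume with $\lambda_2\ge\lambda(1+cn^{-10})$. All
constants here are independent of $n$, and integrals are averages over
$\mathbb{RP}^n$.

Let $\mathcal{H}_l$ be the space of spherical harmonics of degree $l$. Fix a
point $q$, and let $Z_l$ be the reproducing kernel of $\mathcal{H}_l$ at $q$, so
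that $|Z_l|\le\dim\mathcal{H}_l$. Put
$N=\dim\mathcal{H}_2+\dim\mathcal{H}_4\le Cn^4$, and define $h$ by
$$
\Bigl(2\lambda+\frac{n-2}2\Delta\Bigr)h=\frac{2\lambda}N(Z_2+Z_4).
$$
Then $|h|\le1$ and $\int h=0$. If $f\in\mathcal{H}_2$, then
$|\nabla f|^2=\lambda f^2-\frac12\Delta f^2$ and
$f^2\in\mathcal{H}_0\oplus\mathcal{H}_2\oplus\mathcal{H}_4$. If also $f(q)=0$, it
follows that
\begin{equation}\label{firstvar}
\int h\bigl((n-2)|\nabla f|^2-n\lambda f^2\bigr)=
-\frac{2\lambda}N\int f^2(Z_2+Z_4)=\frac2N\int|\nabla f|^2.
\end{equation}

For $0<t<1/n$ consider the form
$$
B(f)=\int e^{(n-2)th}|\nabla f|^2-\lambda\Bigl(1+\frac tN\Bigr)\int e^{nth}f^2.
$$
Let $f=f_1+f_2$, where $f_1\in\mathcal{H}_2$, $f_1(q)=0$ and
$f_2\perp\mathcal{H}_0\oplus\mathcal{H}_2$. Such functions form a subspace of
codimension two. The next eigenvalue $4(n+3)$ exceeds $2\lambda$, so
\eqref{firstvar} and Taylor's formula give
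\begin{gather*}
B(f_1)\ge\Bigl(\frac tN-Cn^2t^2\Bigr)\|\nabla f_1\|_2^2,\qquad
B(f_2)\ge\Bigl(\frac12-Cnt\Bigr)\|\nabla f_2\|^2_2,\\
|B(f_1,f_2)|\le Cnt\|\nabla f_1\|_2\|\nabla f_2\|_2.
\end{gather*}
If $t=c/(n^2N)$ with $c$ small, then $B\ge0$ on this subspace. Hence the metric
$e^{2th}g_0$ has $\lambda_2\ge\lambda(1+t/N)\ge\lambda(1+c'n^{-10})$. By Jensen's
inequality its volume is at least that of $g_0$, so normalizing the volume does
not decrease $\lambda_2$. $\Box$

\section{Proofs of Theorems~\ref{main} and~\ref{model} and of
Corollary~\ref{dirac}}\label{proofs}

\noindent{\bf Proof} of Theorem~\ref{main}. We prove it for non-atomic measures
of index at most $k$. Their deficit is non-negative by Proposition~\ref{rigid}.
If the statement fails, there are such measures $\mu_n$ with $D(\mu_n)\le D_0$
and
\begin{equation}\label{contra}
\|\mu_n-\nu_x\|^2_{x,*}+\eps(x)>nD(\mu_n)\quad\text{for all configurations }x.
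\end{equation}
This property is conformally invariant, so we can apply Corollary~\ref{satur}.
It gives at most $k$ frames, including the base frame. Complete them to a
configuration by adding copies of the origin. By Lemma~\ref{bound}, the
left-hand side of~\eqref{contra} is bounded for these configurations. Hence
$D(\mu_n)\to0$. Now Corollary~\ref{satur} gives $k$ standard profiles, and
Proposition~\ref{localprop} contradicts~\eqref{contra}. $\Box$

\medskip
\noindent{\bf Proof} of Theorem~\ref{model}. The upper bound is
Proposition~\ref{modelprop}. Suppose that $D(h_{x^n})=o(\eps(x^n))$ for some
sequence $x^n$. Then $D(h_{x^n})\to0$, so
$\mu_n=\lambda_k(M,h_{x^n})\nu_{x^n}$ has $k$ separated frames with non-zero
profiles. A frame separated from all points of $x^n$ has zero profile. So each
of the $k$ frames stays at a bounded distance from its own point of $x^n$, up to
sign on $\RP$. It follows that $\eps(x^n)\to0$.

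After normalizing $x_0^n=0$, the points of $x^n$ are themselves separated frames
with standard profiles. Proposition~\ref{localprop} gives configurations at
distance $o(1)$ from $x^n$, and hence $\eps(x^n)\le CD(h_{x^n})$. This is a
contradiction. $\Box$

\medskip
\noindent{\bf Proof} of Corollary~\ref{dirac}. Let $\mu$ be non-atomic of index
at most $k$. We use the embedding $W^{1,4}\subset H^1\cap C^{1/2}$. The statement
is trivial if $D(\mu)>\pi$, since all masses are bounded. Otherwise take $x$ from
Theorem~\ref{main}. On $\Sp$ apply $\Psi=T_{x_0}$ to arrange that $x_0=0$. Let
$q_i$ be the center of $x_i$. Its scale satisfies $r_i\le\eps(x)\le CD(\mu)$. If
$\|\varphi\|_{W^{1,4}}\le1$, then $\|\varphi\|_x\le C$ and
$$
\Bigl|\int\varphi\,d\beta_i-8\pi\varphi(q_i)\Bigr|\le
C\int\dist(\cdot,q_i)^{1/2}d\beta_i\le C\sqrt{r_i}\qquad(i\ge1).
$$
Together with~\eqref{maineq} this proves the Corollary. $\Box$

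\medskip
Let us finally check the optimality statements on $\RP$.

\emph{The Sobolev exponent.} Take $h_x$ with $k-1$ bubbles of scale $r$ at fixed
distinct points, so that $D\le Cr$. Among $k$ disjoint discs of radius $r$ at
distance $O(r)$ from $p_1$, one contains none of the $q_i$. A bump function on
this disc shows that the distance in $(W^{1,p})^*$ is at least $cr^{1-2/p}$. For
$2<p<4$ this is not $O(\sqrt D)$.

\emph{The power two.} Let $Y\ne0$ be a spherical harmonic of degree $6$. It is
orthogonal to constants and to products of two harmonics of degree $2$. So the
metric with area measure $6(1+tY)\,dv$ has $\lambda_1\ge1-Ct^2$. Add $k-1$
sufficiently small bubbles at fixed distinct points. The asymptotic
orthogonality used in Proposition~\ref{modelprop} gives $D\le Ct^2$. Now test
with $Y\psi$, where $\psi\ge0$ is smooth and vanishes only at the $q_i$ and at
the centers of the bubbles. This shows that the distance in
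Corollary~\ref{dirac} is at least $ct$, even in $(C^1)^*$. For a configuration
satisfying~\eqref{maineq}, the $(C^1)^*$ distance is at most
$C\|\mu-\nu_x\|_{x,*}+Ct^2$. Hence $\|\mu-\nu_x\|_{x,*}\ge ct$ as well.

\emph{The threshold.} Consider the measure $\sum_{i=1}^k\pr_*\gamma_{y_i}$, with
$k$ bubbles shrinking to distinct points. The proof of
Proposition~\ref{modelprop}, without $A_*$, gives $D\le4\pi+o(1)$. A
configuration has only $k-1$ bubbles. So, along a subsequence, the density of
$\nu_x$ stays bounded near one of the $k$ points. Logarithmic test functions
centered there show that the left-hand side of~\eqref{maineq} is unbounded. Thus
Theorem~\ref{main} fails for $D_0>4\pi$.

\end{document}
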